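\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\Sn}{\mathfrak{S}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\hi}{\mathsf{H}}
\newcommand{\mi}{\mathsf{M}}
\newcommand{\lo}{\mathsf{L}}
\DeclareMathOperator{\HH}{HH}
\DeclareMathOperator{\HHH}{HHH}
\DeclareMathOperator{\Hilb}{Hilb}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\low}{low}
\DeclareMathOperator{\rev}{rev}
\DeclareMathOperator{\sgn}{sgn}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{thm}{Theorem}[section]
\newtheorem{defn}{Definition}[section]

\title{Syzygies of torus link homology and the nabla operator}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The triply graded homology of the $(m,n)$ torus link is a module over a polynomial ring in $d=\gcd(m,n)$ variables. Its Hilbert series is known. We find all the terms of its minimal free resolution. The group $\Sn_d$ acts on the resolution, each irreducible representation occurs in only one homological position, and we give a finite formula for its multiplicity. As consequences, we express the bigraded Betti numbers of every power of the diagonal ideal of $(\CC^2)^n$ through the operator $\nabla$, and we compute the mixed Hodge numbers of the top open positroid variety in every Grassmannian.
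\end{abstract}

\maketitle

\section{Introduction}

We first set up notation, with gradings as in \cite{HM}. Let $R_N=\CC[x_1,\dots,x_N]$, with each variable in degree $q$, and let $B_i=R_N\otimes_{R_N^{s_i}}R_N$. A \emph{Soergel bimodule} is a summand of a sum of shifted tensor products of the $B_i$. Each braid on $N$ strands determines a complex of Soergel bimodules, denoted by the same symbol, through
\begin{align}
\sigma_i=[B_i\to\underline{R_N}],\qquad \sigma_i^{-1}=[\underline{R_N}\to q^{-1}B_i].
\end{align}
The underlined term has cohomological degree $0$. The tensor product $YY'$ is drawn with $Y$ above $Y'$, and $Y\sqcup Y'$ is drawn with $Y$ to the left of $Y'$. We write $1_k$, or just $1$, for identity strands. Strands point upward, and at a positive crossing the strand moving right passes over.

Let $\HHH(Y)$ be the homology of the complex $\HH(Y)$ obtained by applying Hochschild cohomology to each term of $Y$. We record cohomological degree by $T$ and Hochschild degree by $a$, so that $\Hilb\HHH(R_1)=(1+a)/(1-q)$, and we put $t=T^2/q$. A polynomial in front of a complex stands for a direct sum of shifts.

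Fix $m,n\geq1$, and set $d=\gcd(m,n)$ and $\delta=(mn-m-n+d)/2$. Let $X_{m,n}$ be the positive braid on $m+n$ strands whose first $m$ strands cross over the last $n$. It closes up to the $(m,n)$ torus link, and the $d$ components pass through positions $1,\dots,d$. Hence
\begin{align}
M_{m,n}=\HHH(X_{m,n})
\end{align}
is a finitely generated module over $R=R_d$.

Elias and Hogancamp computed $\Hilb M_{n,n}$ \cite{EH}. Hogancamp and Mellit computed $\Hilb M_{m,n}$ in general and showed that $M_{m,n}$ lives in even $T$-degrees \cite{HM}. Wilson \cite{Wilson} lifted $\Hilb M_{n,n}$ to a symmetric function, and compressed it into a finite sum over barred words in which each bar contributes a denominator $1-q$. He conjectured that the numerator is $\nabla p_{1^n}$; Kim and Oh have proved the version of this conjecture for all torus links \cite{KO}. Related $\Sn_d$-characters of affine Springer fibers are computed in \cite{BHM}. The numerator of $\Hilb M_{m,n}$ is the Euler characteristic of the minimal free resolution of $M_{m,n}$. Our subject is the individual terms of that resolution.

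This problem has arisen in three forms. First, Hogancamp and Mellit ask for the module structure of torus link homology \cite[\S1.2]{HM}. Second, let $J\subset\CC[x_1,y_1,\dots,x_n,y_n]$ be the \emph{diagonal ideal}, generated by the alternating polynomials. Haiman showed that its minimal generators are counted by the $q,t$-Catalan number \cite{H1,H2}. A formula for the higher Betti numbers of $J^k$ was conjectured, to our knowledge, by Lee, Li, and Loehr \cite{LLL}. By work of Gorsky and Hogancamp \cite{GH}, these are Betti numbers of $M_{n,kn}$. Third, Galashin and Lam computed the cohomology of the top open positroid variety in $\mathrm{Gr}(m,m+n)$ when $d=1$ \cite{GL}. For $d>1$ the Hilbert series of $M_{m,n}$ only determines an equivariant version of this cohomology.

Our formula, like Wilson's, is a symmetric function written as a finite sum, but it describes the module rather than its Hilbert series. Our symmetric function records an action of $\Sn_d$ permuting the components. Our finite sum runs over partitions of $d$, and each part plays the role of a bar: it contributes one free variable.

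In Section \ref{sec:rec}, we prove a terminating recurrence for the summands. In Section \ref{sec:bounds}, we prove two bounds on the syzygies of modules over $R\rtimes\Sn_d$. In Section \ref{sec:finite}, we show that both bounds apply to $M_{m,n}$. The outcome, Theorem \ref{thm:main}, is that the irreducible representation $V_\lambda$ occurs in $\Tor_i^R(M_{m,n},\CC)$ only when $i$ equals
\begin{align}
\low(\lambda)=\sum_{j\geq1}\min(\lambda_j,j-1),
\end{align}
the number of cells of $\lambda$ strictly below the diagonal, together with a formula for its multiplicity. Section \ref{sec:cons} returns to the three forms of the problem. In particular, we prove that
\begin{align}
\Hilb\Tor_i^{\CC[x,y]}(J^k,\CC)=(-1)^i\sum_{\substack{\lambda\vdash n\\ \low(\lambda)=i}}f^\lambda\,\langle\nabla^ks_{\lambda'},e_n\rangle,
\end{align}
where $f^\lambda=\dim V_\lambda$.

\section{A finite recurrence}
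\label{sec:rec}

We write $\simeq$ for homotopy equivalence, and $Y\sim Y'$ when $\HHH(Y)\cong\HHH(Y')$. Top variables are written $x_i$ and bottom variables $x_i'$. A \emph{cut} on strand $i$ is the complex $[qR_N\xrightarrow{x_i}\underline{R_N}]$. The \emph{box} on $l$ strands is $W_l=R_l\otimes_{R_l^{\Sn_l}}R_l$. Its top strands are \emph{outputs} and its bottom strands are \emph{inputs}. Let $\overline W_l$ be $W_l$ with a cut on every output. Put $\rho=q/T$ and $[c]!=\prod_{i=1}^c(1-q^i)/(1-q)$. We use the following standard facts; see \cite{EH,HM}.
\begin{enumerate}
\item The variables at the two ends of a strand of a braid act by homotopic maps. Hence cuts slide along strands.
\item We have $YY'\sim Y'Y$. For $Y$ on $N$ strands we have the Markov moves $(Y\sqcup1)\sigma_N\sim Y\sim(1\sqcup Y)\sigma_1$, which respect the variables of $Y$.
\item We have $\sigma_iW_l\simeq\rho W_l\simeq W_l\sigma_i$. For $c\le l$, multiplying $W_l$ on either side by $1_{l-c}\sqcup W_c$ gives $[c]!\,W_l$.
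\end{enumerate}

The next two lemmas are small cases of the calculus of colored crossings and its skein relation \cite{HRW}. We include proofs to fix the shifts. On $l+1$ strands, number the variables $0,\dots,l$, so that $\sigma_j$ involves $x_{j-1}$ and $x_j$, and set
\begin{align}
Y_j=W_{l+1}\big/\big((x_0'-x_0)(x_0'-x_1)\cdots(x_0'-x_j)\big).
\end{align}
Thus $Y_0=1\sqcup W_l$ and $Y_l=W_{l+1}$.

\begin{lemma}
\label{lem:two}
Each $Y_j$ is a Soergel bimodule. For $1\leq j\leq l$,
\begin{align}
\sigma_j\cdots\sigma_1Y_0&\simeq T^{1-j}\,[Y_j\to\underline{Y_{j-1}}],\label{eq:pos}\\
\sigma_j^{-1}\cdots\sigma_1^{-1}Y_0&\simeq q^{-j}T^{j-1}\,[\underline{qY_{j-1}}\to Y_j],\label{eq:neg}
\end{align}
where the first map is the projection and the second is multiplication by $x_0'-x_j$.
\end{lemma}

\begin{proof}
Let $S=\CC[x_0,\dots,x_l]$, $f_j=\prod_{i\leq j}(z-x_i)$, and $C_j=S[z]/(f_j)$, so that $C_{-1}=0$. Tensoring over $S^{\Sn_{l+1}}[z]$ with $\CC[x']$, where $z\mapsto x_0'$, takes $C_j$ to $Y_j$ and commutes with left multiplication by each $B_i$. So we may work with the $C_j$.

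Let $S'\subset S$ be the invariants of $x_{j-1}\leftrightarrow x_j$, and let $u=z-x_{j-1}$. Over $S'[z]$, the ring $S[z]$ is free on $1,u$, and the ideal $(f_{j-1})$ is free on $f_j,f_{j-2}u$. Therefore
\begin{align}
B_jC_{j-1}=C_j\oplus qC_{j-2},\qquad B_jC_{j-2}=C_{j-2}\oplus qC_{j-2}.
\end{align}
In particular $Y_j$ is a summand of $B_jY_{j-1}$, which gives the first claim by induction. The projection between these two modules is the identity on the second summands. So $B_j[C_{j-1}\to C_{j-2}]\simeq[C_j\to C_{j-2}]$, and this complex maps to $[C_{j-1}\to C_{j-2}]$ by projections. Taking the cone and cancelling $C_{j-2}$ gives
\begin{align}
\sigma_j[C_{j-1}\to\underline{C_{j-2}}]\simeq T^{-1}[C_j\to\underline{C_{j-1}}],
\end{align}
and \eqref{eq:pos} follows. For \eqref{eq:neg}, apply $\Hom_S(-,S)$. This replaces each $\sigma_i$ by $\sigma_i^{-1}$. The residue pairing identifies the dual of $C_j$ with $q^{-j}C_j$, and the dual of the projection with multiplication by $z-x_j$.
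\end{proof}

\begin{lemma}
\label{lem:moves}
\begin{enumerate}
\item[(a)] A box slides past any strand that passes over all of its strands or under all of them.
\item[(b)] For $l\geq1$ there is a distinguished triangle
\begin{align}
\rho^{2l}q^{-l}t\,Y_0\to\sigma_1\cdots\sigma_l\sigma_l\cdots\sigma_1Y_0\to\rho^{2l-1}q^{-l}\big[qW_{l+1}\xrightarrow{x_0'-x_0}\underline{W_{l+1}}\big].
\end{align}
\item[(c)] $(Y\sqcup1_1)(1\sqcup\overline W_{l+1})\sim(q^l+a)\,Y(1\sqcup\overline W_l)$.
\item[(d)] $(1_k\sqcup Y)(X_{k,l}\sqcup1)\sim Y\big((\sigma_{l-1}\cdots\sigma_1)^k\sqcup1\big)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Rotating \eqref{eq:pos} by a half turn, with $j=l$, gives the same formula for $(W_l\sqcup1)\sigma_l\cdots\sigma_1$, except that $\prod_{i<l}(x_0'-x_i)$ is replaced by $\prod_{i>0}(x_l-x_i')$. These products agree in $W_{l+1}$. Indeed, both are the divided difference at $x_l,x_0'$ of the polynomial $\prod_i(\xi-x_i)=\prod_i(\xi-x_i')$. The other cases follow by reflecting and inverting.

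(b) The composite $qY_l\to qY_{l-1}\to Y_l$ is multiplication by $x_0'-x_l$. The octahedral axiom and Lemma \ref{lem:two} give a triangle
\begin{align}
t^{1-l}\sigma_l^{-1}\cdots\sigma_1^{-1}Y_0\to\sigma_l\cdots\sigma_1Y_0\to q^{-1}T^{1-l}\big[qW_{l+1}\xrightarrow{x_0'-x_l}\underline{W_{l+1}}\big].
\end{align}
Multiply on the left by $\sigma_1\cdots\sigma_l$ and use facts (1) and (3).

(c) Up to regrading, $\HH$ is derived restriction to the diagonal, and we may restrict the last strand first. Resolve $W_{l+1}$ by the Koszul complex on the elements $e_i(x)-e_i(x')$. When the last top and bottom variables both equal $z$, these become $\epsilon_i+z\epsilon_{i-1}$, where $\epsilon_i$ is the corresponding difference for the other $l$ strands and $\epsilon_0=\epsilon_{l+1}=0$. A triangular change of basis turns them into $\epsilon_1,\dots,\epsilon_l,0$. So the restriction is a sum of two copies of $W_l[z]$, in degrees $a$ and $q^l$. The last cut removes $z$.

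(d) We have $X_{k,l}=\sigma_l\cdots\sigma_1(1\sqcup X_{k-1,l})$. A Markov move on the left leaves $\sigma_{l-1}\cdots\sigma_1X_{k-1,l}$, which equals $X_{k-1,l}(1_{k-1}\sqcup\sigma_{l-1}\cdots\sigma_1)$. Now use induction on $k$.
\end{proof}

Consider words in three letters $\hi>\mi>\lo$, which we think of as heights. If $u'$ is a rearrangement of $u$, let $\langle u'\leftarrow u\rangle$ be the braid from $u$ at the bottom to $u'$ at the top in which equal letters do not cross and higher letters pass over lower ones. These braids compose: $\langle u''\leftarrow u'\rangle\langle u'\leftarrow u\rangle=\langle u''\leftarrow u\rangle$. For a binary word $v$, let $v^\hi$ be the result of replacing $1$ by $\mi$ and $0$ by $\hi$. Define $v^\lo$ in the same way.

\begin{defn}
Let $v$ and $w$ be binary words with $l$ ones each, and with $i$ and $j$ zeros respectively. Let $D(v,w)$ be the positive braid $\langle\lo^jv^\hi\leftarrow\hi^iw^\lo\rangle$ with $\overline W_l$ inserted on the $\mi$-strands. Let $e(v,w)$ be the number of crossings of this braid minus $i+j$. We call $(v,w)$ \emph{anchored} if every component of the closure meets the box.
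\end{defn}

By Lemma \ref{lem:moves}(a), the box may be inserted at any intermediate word in which the letters $\mi$ are adjacent. These are the diagrams of \cite{HM}, with $\overline W_l$ in place of the projector used there. The recurrence below is also theirs, with $q$ and $t$ exchanged. Conners found a similar exchange for a column projector in $y$-ified homology \cite{Conners}.

\begin{thm}
\label{thm:rec}
If $(v,w)$ is anchored, then $\Hilb\HHH(D(v,w))=\rho^{e(v,w)}g(v,w)$, where $g(v,w)\in\mathbb N[q^{\pm1},t,a]$ is determined by $g(\emptyset,\emptyset)=1$ and
\begin{align}
g(v1,w1)&=(q^l+a)\,g(v,w),\label{eq:r1}\\
g(v0,w1)&=g(v,1w),\qquad g(v1,w0)=g(1v,w),\label{eq:r2}\\
g(v0,w0)&=q^{-l}g(1v,1w)+q^{-l}t\,g(0v,0w).\label{eq:r3}
\end{align}
Here $l$ is the number of ones in $v$.
\end{thm}

\begin{proof}
We induct on the total length of the pair, then on its number of zeros, and then on the number of zeros at the end of the first word. A nonempty anchored pair contains a one, so every rule makes progress. The moves below keep each component attached to the box. Let $v$ and $w$ have $i$ and $j$ zeros, and let $v$ have $l$ ones.

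Rule \eqref{eq:r1} is Lemma \ref{lem:moves}(c).

Next, $D(v0,w1)=(U\sqcup1)\Theta(V\sqcup1)$, where $\Theta$ is $\sigma_l\cdots\sigma_1(1\sqcup\overline W_l)$ placed on the last $l+1$ strands, and
\begin{align}
U=\langle\lo^jv^\hi\leftarrow\lo^j\hi^i\mi^l\rangle,\qquad V=\langle\lo^j\hi^i\mi^l\leftarrow\hi^i\mi w^\lo\rangle.
\end{align}
In $V$ we have renamed the last $\hi$ as $\mi$. This changes nothing, since that strand only crosses $\lo$-strands. Slide the box to the top of $\Theta$, remove $\sigma_l$ by a Markov move, and absorb the other $l-1$ crossings. We get $\rho^{l-1}D(v,1w)$, and $e$ has dropped by $l-1$. The case $(v1,w0)$ is the same argument upside down.

Finally, $D(v0,w0)=(U\sqcup1)\Theta(V\sqcup1)$, where now
\begin{align}
U&=\langle\lo^j\mi v^\hi\leftarrow\lo^j\hi^i\mi^{l+1}\rangle,\qquad V=\langle\lo^j\hi^i\mi^{l+1}\leftarrow\hi^i\mi w^\lo\rangle,\\
\Theta&=\sigma_1\cdots\sigma_l\sigma_{l+1}\sigma_l\cdots\sigma_1(1\sqcup\overline W_l\sqcup1).
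\end{align}
Remove $\sigma_{l+1}$ by a Markov move, slide the $l$ cuts to the top of what remains of $\Theta$, and apply Lemma \ref{lem:moves}(b).

The first term of the triangle gives $U(1\sqcup\overline W_l)V$. This is what we get from $D(0v,0w)$ by a Markov move on the left. That move joins the first $\lo$ and the first $\hi$ into one strand, which passes under the $\hi$-strands, over the $\lo$-strands, and to the left of the box.

The third term gives the cone of $x_0'-x_0$ on $\HH(U(1\sqcup W_{l+1})V)$, with outputs $1,\dots,l$ cut. Follow the strand backward from input $0$ until it reaches an output. This is not output $0$, because $(v0,w0)$ is anchored. So it is a cut output, and $x_0'$ is null-homotopic. The cone is therefore the cone of $x_0$, which is $\HH(D(1v,1w))$.

Since $e(v0,w0)=e(0v,0w)+2l=e(1v,1w)+2l-1$, the two outer terms have homology in $T$-degrees of the same parity. The connecting map vanishes, and \eqref{eq:r3} follows.
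\end{proof}

We apply the recurrence to cables. For a complex $Y$ on $d$ strands, put
\begin{align}
\cH(Y)=\HHH\big(X_{m,n}(Y\sqcup1)\big).
\end{align}
Divide the $m+n$ strands into consecutive blocks of size $d$. The braid $X_{m,n}$ moves each block rigidly and permutes the blocks in a single cycle. So braids, boxes, and cuts can be moved from any block to any other. In particular, $\cH(Y)$ is unchanged when $Y$ is conjugated by a braid.

\begin{defn}
Let $\mu\vdash d$ have $l$ parts and column lengths $l=c_1\geq\dots\geq c_s>0$. Set
\begin{align}
w_\mu=1^{c_1-c_2}0^{c_2}\,1^{c_2-c_3}0^{c_3}\cdots1^{c_s},\qquad \nu(\mu)=\sum_{j\geq2}\binom{c_j}{2}.
\end{align}
Let $\beta_\mu^+$ and $\beta_\mu^-$ be the positive and negative permutation braids that sort $w_\mu$ at the bottom into $1^l0^{d-l}$ at the top, without crossing equal letters. Put $G_\mu^\pm=(W_l\sqcup1)\beta_\mu^\pm$.
\end{defn}

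Divide the $d$ positions into consecutive \emph{groups} of sizes $c_1,\dots,c_s$. The braid carries the last $c_{j+1}$ positions of group $j$ in parallel onto group $j+1$, and it carries all other positions into group $1$. So every component of the closure meets the box. The number of crossings is $\sum_{j\geq2}c_j^2=2\nu(\mu)+d-l$. We write $\rev$ for reversal of words and set
\begin{align}
g_\mu=g\big(1^l0^m,\;0^{n-d}\rev(w_\mu)\big).
\end{align}

\begin{cor}
\label{cor:even}
Both $\cH(G_\mu^+)$ and $\cH(G_\mu^-)$ live in even $T$-degrees and are free of finite rank over the ring generated by the $l$ output variables. With $\nu=\nu(\mu)$,
\begin{align}
\Hilb\cH(G_\mu^+)=\frac{(q/t)^{\delta+\nu}g_\mu}{(1-q)^l},\qquad
\Hilb\HHH(G_\mu^+)\big|_{a=0}=\frac{(q/t)^{\nu}q^{\binom l2}}{(1-q)^l}.\label{eq:series}
\end{align}
\end{cor}

\begin{proof}
Suppose the cone of a variable $x$ has only even homology. The long exact sequence shows that $x$ is surjective on the odd homology of the original complex, which must then vanish, and that $x$ is injective on the even homology. Applying this $l$ times, we see that it suffices to treat the complexes with all outputs cut.

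Conjugating by the half twist reflects $G_\mu^+$ from left to right. With its outputs cut, the reflection is $D(1^l,\rev(w_\mu))$. For this pair $e=2\nu$ and $g=\prod_{i<l}(q^i+a)$, which gives the second formula. If we place the reflection at the bottom of the last block of $X_{m,n}$, we obtain exactly $D(1^l0^m,0^{n-d}\rev(w_\mu))$. For this pair $e=2\delta+2\nu$, which gives the first formula.

Now place $G_\mu^-$ on top of the first block, and let $w=w_\mu0^{n-d}$. The braid below the box is
\begin{align}
\langle\mi^l\lo^{n-l}\hi^m\leftarrow\hi^mw^\lo\rangle=(1_l\sqcup U)(X_{l,l}\sqcup1)(1_l\sqcup V),
\end{align}
where $U=X_{m,n-l}$ and $V=\langle\mi^l\hi^{m-l}\lo^{n-l}\leftarrow\hi^{m-l}w^\lo\rangle$. Slide the box down through $X_{l,l}$, apply Lemma \ref{lem:moves}(d), and absorb the resulting $l(l-1)$ crossings. We obtain $\rho^{l(l-1)}D(1^l0^{m-l},w)$. For this pair
\begin{align}
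e=mn-(2\nu+d-l)-l^2-(m+n-2l)\equiv2\delta\equiv0\pmod 2.
\end{align}
All three pairs are anchored, so Theorem \ref{thm:rec} applies.
\end{proof}

\section{Two bounds}
\label{sec:bounds}

This section does not involve links. Let $A=R\rtimes\Sn_d$, and let $Z=R^{\Sn_d}$ be its center. Modules are graded, and we identify left and right modules by the anti-involution fixing each $x_i$ and $s_i$. The simple modules are the $V_\lambda$, with $V_{(d)}$ trivial. Their projective covers are $F_\lambda=R\otimes V_\lambda$. Partitions are ordered by dominance, and $\Frob$ is the graded Frobenius characteristic. As in \cite{Mac}, $P_\mu(X;q)$ is the Hall--Littlewood polynomial, and $Q'_\mu=\sum_\lambda K_{\lambda\mu}(q)s_\lambda$ is the dual basis.

Let $\widetilde K_\mu$ be the largest quotient of $F_\mu$ all of whose composition factors $V_\lambda$ have $\lambda\geq\mu$. Let $K_\mu$ be the largest quotient of $\widetilde K_\mu$ in which $V_\mu$ occurs only once. We quote the following results of Kato \cite{K1,K2}.
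\begin{enumerate}
\item[(K1)] The kernel of $F_\mu\to\widetilde K_\mu$ has a finite filtration by shifts of modules $\widetilde K_\eta$ with $\eta<\mu$.
\item[(K2)] $E_\mu=\End_A(\widetilde K_\mu)$ is a polynomial ring in $\ell(\mu)$ variables. The module $\widetilde K_\mu$ is free of finite rank over it, and $\widetilde K_\mu\otimes_{E_\mu}\CC=K_\mu$.
\item[(K3)] $\Frob K_\mu=Q'_\mu$.
\end{enumerate}
Let $\low^+(\lambda)=\sum_j\min(\lambda_j,j)$, so that $\low(\lambda)+\low^+(\lambda')=d$. We say an object of the derived category is \emph{built from} a family if it is a finite iterated extension of $q$-shifts of members of that family. The shift $[i]$ moves a module to cohomological degree $-i$.

\begin{lemma}
\label{lem:built}
$V_\lambda$ is built from objects $K_\mu[i]$ with $i\leq\low(\lambda)$ and $i+\ell(\mu)\leq\low^+(\lambda)$.
\end{lemma}

\begin{proof}
Let $G=GL(E)$ with $E=\CC^d$. Let $B$ be the lower triangular subgroup and $\mathfrak n$ the strictly lower triangular matrices. For $\gamma\in\mathbb Z^d$ let $\mathcal O(\gamma)=G\times^B\CC_\gamma$, so that $H^0(\mathcal O(\lambda))$ has highest weight $\lambda$. For a $B$-stable subspace $\mathfrak v\subseteq\mathfrak n$, define
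\begin{align}
\Phi(\mathfrak v,\gamma)=\big((E^*)^{\otimes d}\otimes R\Gamma(G\times^B\mathfrak v,\mathcal O(\gamma))\big)^G.
\end{align}
This is a complex of $A$-modules. The group $\Sn_d$ permutes the factors $E^*$, and $x_i$ acts on the $i$th factor by the tautological matrix $G\times^B\mathfrak v\to\mathfrak{gl}(E)$. Schur--Weyl duality gives $\Phi(0,\lambda)=V_\lambda$. We need three consequences of Bott's theorem. Let $\alpha_r$ be the $r$th simple root.
\begin{enumerate}
\item[(B1)] If $\gamma_d<0$, then $\Phi(\mathfrak v,\gamma)=0$. Indeed, all weights of $\CC[\mathfrak v]\otimes\CC_\gamma$ have negative last entry, so no polynomial representation occurs in the cohomology.
\item[(B2)] If $\mathfrak v$ is stable under the $r$th minimal parabolic and $\gamma_{r+1}=\gamma_r+1$, then $\Phi(\mathfrak v,\gamma)=0$.
\item[(B3)] If $\mathfrak v$ is stable under that parabolic and $\gamma_{r+1}>\gamma_r+1$, then $\Phi(\mathfrak v,\gamma)\cong\Phi(\mathfrak v,s_r\gamma-\alpha_r)[-1]$.
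\end{enumerate}

First we show that $\Phi(\mathfrak n,\mu)=K_\mu$ for $\mu\vdash d$. By Broer's theorems \cite{Broer}, $\mathcal O(\mu)$ has no higher cohomology on $G\times^B\mathfrak n$, and its sections are generated in degree zero over $\CC[\mathfrak{gl}(E)]$. Their graded multiplicities are then the $K_{\lambda\mu}(q)$, so $\Phi(\mathfrak n,\mu)$ is a module with character $Q'_\mu$. By the first fundamental theorem of invariant theory \cite{Procesi}, the equivariant polynomial maps $\mathfrak{gl}(E)\to\End(E^{\otimes d})$ are generated by $A$ and by traces of powers. Those traces vanish on $\mathfrak n$, so our module is generated over $A$ in degree zero. It is therefore a quotient of $K_\mu$, and (K3) gives equality.

Next, let $\mathfrak n_j\subseteq\mathfrak n$ consist of the matrices supported in the first $j$ columns. Suppose the \emph{tail} $\tau=(\gamma_{j+1},\dots,\gamma_d)$ is a partition. The Koszul complex of $\mathfrak n_j\subseteq\mathfrak n_{j+1}$ builds $\Phi(\mathfrak n_j,\gamma)$ from the objects $\Phi(\mathfrak n_{j+1},\gamma')[\,|\epsilon|\,]$. Here $\epsilon=(\epsilon_2,\epsilon_3,\dots)$ has entries $0$ or $1$, and $\gamma'$ is obtained by replacing $\tau$ with
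\begin{align}
(\tau_1+|\epsilon|,\;\tau_2-\epsilon_2,\;\tau_3-\epsilon_3,\;\dots).
\end{align}
By (B1) and (B2), we may discard $\gamma'$ unless the new tail $\tau^-=(\tau_2-\epsilon_2,\tau_3-\epsilon_3,\dots)$ is a partition. Since $\epsilon_r+\min(\tau_r-\epsilon_r,p-1)\leq\min(\tau_r,p)$ for every $p$, we have
\begin{align}
|\epsilon|+\low(\tau^-)&\leq\low(\tau),\\
|\epsilon|+\low^+(\tau^-)&\leq\low^+(\tau)-1\qquad\text{if }\tau\neq0.
\end{align}
The entry $\tau_1+|\epsilon|$ is positive if $\tau\ne0$. If $\tau=0$, only $\epsilon=0$ survives. Running through $j=0,\dots,d-1$, we find that $V_\lambda$ is built from objects $\Phi(\mathfrak n,\gamma)[i]$, where $\gamma$ has $l$ positive entries followed by zeros, $i\leq\low(\lambda)$, and $i+l\leq\low^+(\lambda)$.

It remains to show that such a $\Phi(\mathfrak n,\gamma)$ is built from objects $K_\mu[-p]$ with $p\geq0$ and $\ell(\mu)=l$. We use a standard straightening argument; compare \cite{Bez}. Suppose $\gamma_r<\gamma_{r+1}$, and let $\mathfrak v$ be the nilradical of the $r$th minimal parabolic. It is a hyperplane in $\mathfrak n$, so for every weight $\eta$ there is a triangle
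\begin{align}
q\,\Phi(\mathfrak n,\eta+\alpha_r)\to\Phi(\mathfrak n,\eta)\to\Phi(\mathfrak v,\eta).
\end{align}
If $\gamma_{r+1}=\gamma_r+1$, then (B2) gives $\Phi(\mathfrak n,\gamma)\cong q\,\Phi(\mathfrak n,s_r\gamma)$. Otherwise, use (B3) and the triangles for $\eta=\gamma$ and $\eta=s_r\gamma-\alpha_r$. They build $\Phi(\mathfrak n,\gamma)$ from
\begin{align}
\Phi(\mathfrak n,\gamma+\alpha_r),\qquad\Phi(\mathfrak n,s_r\gamma),\qquad\Phi(\mathfrak n,s_r\gamma-\alpha_r)[-1].
\end{align}
Each new weight again has $l$ positive entries followed by zeros. It has either a smaller sum of squares, or the same entries with fewer increasing pairs. So the process ends with partitions.
\end{proof}

\begin{thm}
\label{thm:bounds}
Let $M$ be a finitely generated $A$-module such that
\begin{align}
\label{eq:tilt}
\Tor_i^A(K_\mu,M)=0\quad\text{and}\quad\Ext^i_A(\widetilde K_\mu,M)=0
\end{align}
for all $i>0$ and $\mu\vdash d$. Then $V_\lambda$ occurs in $\Tor_i^R(M,\CC)$ only if $i=\low(\lambda)$.
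\end{thm}

\begin{proof}
The multiplicity space of $V_\lambda$ is $\Tor_i^A(V_\lambda,M)$. By Lemma \ref{lem:built} and the first hypothesis, it vanishes for $i>\low(\lambda)$.

By (K2), $K_\mu$ has a Koszul resolution of length $\ell(\mu)$ by sums of shifts of $\widetilde K_\mu$. So $\Ext^j_A(K_\mu,M)=0$ for $j>\ell(\mu)$, and Lemma \ref{lem:built} gives $\Ext_A^j(V_{\lambda'},M)=0$ for $j>\low^+(\lambda')$. Up to a shift, $\Tor_i^R(M,\CC)\cong\Ext_R^{d-i}(\CC,M)\otimes\sgn$. Hence the multiplicity space also vanishes for $i<d-\low^+(\lambda')=\low(\lambda)$.
\end{proof}

\section{A finite formula}
\label{sec:finite}

To connect the last two sections we use the horizontal trace. A graded linear functor $\mathcal F$ on Soergel bimodules is \emph{trace-like} if it comes with natural isomorphisms $\mathcal F(BB')\cong\mathcal F(B'B)$ such that moving $R$ is the identity, and moving a product is the same as moving its factors in turn. Each $\HH^i$ is an example. For a composition $c$ of $d$, let $W_c=W_{c_1}\sqcup W_{c_2}\sqcup\cdots$, let $[c]!=\prod_j[c_j]!$, and let $\varepsilon_c$ be the antisymmetrizer of the Young subgroup $\Sn_c$.

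The universal property of the horizontal trace \cite{BPW} and its computation for Soergel bimodules \cite{EL,GW,GHW} give a trace-like functor $N$ to finitely generated projective right $A$-modules with the following properties.
\begin{enumerate}
\item[(N1)] $N(R)=A$. The endomorphism $x_i$ of $R$ acts by left multiplication by $x_i$. The automorphism $N(R)\simeq N(\sigma_i\sigma_i^{-1})\cong N(\sigma_i^{-1}\sigma_i)\simeq N(R)$ is left multiplication by $\pm s_i$.
\item[(N2)] $N(W_c)\cong[c]!\,\varepsilon_cA$.
\item[(N3)] For every trace-like functor $\mathcal F$ to graded vector spaces, $\mathcal F(R)$ is an $A$-module and $\mathcal F\cong N(-)\otimes_A\mathcal F(R)$.
\end{enumerate}
We apply $N$ to complexes term by term. Multiplication by an element of $Z$ on a bimodule $B$ induces multiplication by the same element on $N(B)$.

The split Grothendieck ring of Soergel bimodules is the Hecke algebra, with $[B_i]=1+T_i$, $[\sigma_i]=-T_i$, and $[W_c]=\sum_{w\in\Sn_c}T_w$. Let $\chi^\lambda$ be its irreducible characters, with $\chi^{(d)}(T_i)=q$. Then
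\begin{align}
\label{eq:char}
N(B)\cong\bigoplus_\lambda\chi^{\lambda'}([B])\,F_\lambda.
\end{align}
Indeed, the multiplicities on both sides are traces on the Hecke algebra. They agree on the $[W_c]$ by (N2), and these elements span its cocenter over $\mathbb Q(q)$.

\begin{lemma}
\label{lem:trace}
The restriction of $\cH$ to Soergel bimodules is trace-like. Hence $M_{m,n}=\cH(R)$ is an $A$-module, and for every bounded complex $Y$ there is a $Z$-linear spectral sequence
\begin{align}
\label{eq:ss}
E_1=N(Y)\otimes_AM_{m,n}\ \Longrightarrow\ \cH(Y).
\end{align}
\end{lemma}

\begin{proof}
Let $B$ be obtained by placing one Soergel bimodule on each block of $d$ strands. By Lemma \ref{lem:moves}(a) for $W_2$, the conjugate $X_{m,n}BX_{m,n}^{-1}$ is homotopy equivalent to a bimodule in degree $0$. On such complexes $H^0$ is fully faithful and monoidal. In the derived category, $X_{m,n}$ is a shift of a permutation bimodule. So $H^0$ identifies the conjugate, naturally and compatibly with products, with $B$ after its blocks are permuted.

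To get $\cH(BB')\cong\cH(B'B)$, pass $B$ through $X_{m,n}$ and around the closure repeatedly. It visits each other block once, where it commutes with $B'$, and then it returns to the first block on the other side of $B'$. The compatibilities just noted, and those of $\HH$, make these maps trace-like. For \eqref{eq:ss}, filter $\HH(X_{m,n}(Y\sqcup1))$ by the degree in $Y$ and use (N3).
\end{proof}

Spectral sequences of this kind appear in \cite{GW}. We now identify $N(G^\pm_\mu)$. We write $(-)^\vee=\Hom_A(-,A)$.

\begin{lemma}
\label{lem:ident}
Let $\nu=\nu(\mu)$ and $l=\ell(\mu)$. Each of the complexes
\begin{align}
N^+=T^{2\nu}N(G^+_\mu),\qquad N^-=T^{2\nu}N(G_\mu^-)^\vee
\end{align}
is homotopy equivalent to a projective resolution of a nonzero finite sum of $q$-shifts of $\widetilde K_\mu$. The graded multiplicity $h_\mu(q)$ for $N^+$ satisfies $h_\mu\Hilb E_\mu=q^{\nu}(1-q)^{-l}$.
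\end{lemma}

\begin{proof}
First we bound the length. Factor $\beta_\mu^\pm$, from the bottom up, by moving the zeros of $w_\mu$ to the right one at a time, starting with the last. Each of these $d-l$ moves takes one strand across the last $c$ ones, for some $c\ge1$, and the values of $c-1$ add up to $2\nu$. Up to a multiplicity, we can split a box $W_c$ off the bottom of $W_l$ and slide it down to just below that move. Do this for every move, starting with the lowest. By Lemma \ref{lem:two}, each move then becomes a two-term complex. So $N^\pm$ is a summand of a complex in degrees $-(d-l),\dots,0$, and we may assume that it is a minimal complex of projectives in those degrees.

Second, we bound the support. The top variables of $G_\mu^\pm$ act on the cohomology of $N(G_\mu^\pm)$. They slide along strands and around the trace, so each acts as one of the $l$ output variables. Thus the cohomology of $N^\pm$ has dimension at most $l$ over $Z$. The terms of $N^\pm$ are free over the polynomial ring $Z$, which has dimension $d$. By the acyclicity lemma, $N^\pm$ is a resolution of $H^\pm=H^0(N^\pm)$, and $H^\pm$ is zero or Cohen--Macaulay of dimension $l$.

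Third, only $F_\lambda$ with $\lambda\leq\mu$ occur in $N^\pm$. To see this, split a box $W_{c_2}$ off the top of $W_l$, move it around the trace, and slide it up through the braid onto group $2$. Split $W_{c_3}$ off this new box, move it onto group $3$, and continue. This shows that $N(G_\mu^\pm)$ is a summand of $N(W_{\mu'}\beta_\mu^\pm)$. The element $[W_{\mu'}]$ acts by zero in the representation $\chi^{\lambda'}$ unless $\lambda'\geq\mu'$, so \eqref{eq:char} gives the claim.

Fourth, only $V_\lambda$ with $\lambda\geq\mu$ occur in $H^\pm$. The characters $\chi^\lambda$ commute with the bar involution, and the bar involution takes $[G^-_\mu]$ to $q^{-\binom l2}[G_\mu^+]$. So $H^+$ and $H^-$ have the same character up to a monomial. Let $h=[W_l]\,T_\beta$, where $\beta$ is the permutation underlying $\beta_\mu^+$. By \eqref{eq:char},
\begin{align}
\Frob H^+=\pm\sum_\lambda\chi^{\lambda'}(h)\,s_\lambda[X/(1-q)].
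\end{align}
Now $P_\eta(X;q^{-1})$ is proportional to $\sum_\lambda K_{\lambda\eta}(q^{-1})s_\lambda[X(1-q^{-1})]$. Hence
\begin{align}
\label{eq:green}
\langle\Frob H^+,P_\eta(X;q^{-1})\rangle\quad\text{is proportional to}\quad\sum_\lambda\chi^\lambda(h)\,q^{n(\eta)}K_{\lambda\eta}(q^{-1}),
\end{align}
where $n(\eta)=\sum_i(i-1)\eta_i$. Let $q$ be a prime power and let $u\in GL_d(\mathbb F_q)$ be unipotent of Jordan type $\eta$. By Green's formula for unipotent characters \cite[Ch.~IV]{Mac}, the sum in \eqref{eq:green} is the trace of $uh$ on functions on complete flags. This trace counts pairs of flags $U,U'$ such that $U_i=U_i'$ for $i\geq l$, and $U'$ and $uU$ are in relative position $\beta$.

Put $r_j=c_1+\dots+c_j$. The strands of $\beta$ that end in the first $r_{j+1}$ positions are those that end in the first $l$ positions together with those that start in the first $r_j$. So any such pair of flags has $U_{r_{j+1}}=U_l+uU_{r_j}$. It follows that
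\begin{align}
U_{r_j}=U_l+(u-1)U_l+\dots+(u-1)^{j-1}U_l.
\end{align}
(Subspaces with this property are studied in \cite{Ram}.) Since $U_{r_s}$ is the whole space, the image of $(u-1)^j$ and $U_{r_j}$ together span $\mathbb F_q^d$. So $\dim\ker(u-1)^j\leq r_j$ for all $j$, which says that $\eta\geq\mu$. Thus \eqref{eq:green} vanishes unless $\eta\geq\mu$. Each $s_\lambda$ is a combination of the $P_\eta(X;q^{-1})$ with $\eta\leq\lambda$, and the fourth claim follows.

Now let $H=H^\pm$ and $U=\Hom_A(F_\mu,H)=\Hom_A(\widetilde K_\mu,H)$. By the third and fourth claims, $H$ is generated by copies of $V_\mu$. So the map $\widetilde K_\mu\otimes_{E_\mu}U\to H$ is surjective. It is bijective on $V_\mu$-isotypic parts, so its kernel only contains $V_\lambda$ with $\lambda>\mu$. A simple quotient of the kernel would give a nonzero element of $\Ext^1_A(H,V_\lambda)$, against the third claim. So the map is an isomorphism. As a $Z$-module, $U$ is a summand of $H$, so it is zero or Cohen--Macaulay of dimension $l$. By (K2) it is free over $E_\mu$.

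Finally, apply (N3) to $\HH^0$. The module $\HH^0(R)=R$ is $F_{(d)}$ or $F_{(1^d)}$. It is $F_{(d)}$ by (N2), because $\HH^0(W_d)$ begins in degree $q^{\binom d2}$. The invariants of $\widetilde K_\mu$ have Hilbert series $q^{n(\mu)}\Hilb E_\mu$, and $n(\mu)=\nu+\binom l2$. Comparing with the second formula in \eqref{eq:series} gives the stated value of $h_\mu$. In particular $H^+\neq0$, and so $H^-\neq0$.
\end{proof}

\begin{defn}
With $g_\mu$ computed by the finite recurrence \eqref{eq:r1}--\eqref{eq:r3}, let
\begin{align}
L_{m,n}=\sum_{\mu\vdash d}q^{\delta+\nu(\mu)}\,g_\mu\,P_\mu(X;q).
\end{align}
\end{defn}

\begin{thm}
\label{thm:main}
For all $m,n\geq1$, the $A$-module $M_{m,n}$ satisfies \eqref{eq:tilt}, and for every $i$,
\begin{align}
\Frob\Tor_i^R(M_{m,n},\CC)=(-1)^i\,t^{-\delta}\sum_{\substack{\lambda\vdash d\\ \low(\lambda)=i}}\langle L_{m,n},s_\lambda\rangle\,s_\lambda.
\end{align}
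\end{thm}

\begin{proof}
Write $M=M_{m,n}$. We first show, by induction upward in dominance order, that $\Tor_i^A(\widetilde K_\mu,M)$ and $\Ext_A^i(\widetilde K_\mu,M)$ vanish for $i>0$. By (K1) and induction, they vanish for $i\geq2$. Consider \eqref{eq:ss} for $Y=G_\mu^+$ and $Y=G_\mu^-$. By Lemma \ref{lem:ident}, the $E_2$-page consists of copies of these $\Tor$ groups in the first case and of these $\Ext$ groups in the second, with an even shift in $T$. It occupies at most two adjacent columns, so the spectral sequence degenerates. Since $M$ is even \cite{HM}, a nonzero $\Tor_1$ or $\Ext^1$ would contribute an odd class to $\cH(G_\mu^\pm)$. Corollary \ref{cor:even} rules this out.

We now know that $\cH(G_\mu^+)\cong T^{-2\nu}h_\mu\,(\widetilde K_\mu\otimes_AM)$ as $Z$-modules, where $\nu=\nu(\mu)$. The left side is Cohen--Macaulay of dimension $\ell(\mu)$ by Corollary \ref{cor:even}. Hence $\widetilde K_\mu\otimes_AM$ is free over $E_\mu$, and (K2) gives $\Tor_i^A(K_\mu,M)=0$ for $i>0$. This proves \eqref{eq:tilt}. Taking Hilbert series, and using \eqref{eq:series} and the value of $h_\mu$, we also get
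\begin{align}
\Hilb(K_\mu\otimes_AM)=t^{-\delta}q^{\delta+\nu}g_\mu.
\end{align}

Let $\chi=\sum_i(-1)^i\Frob\Tor_i^R(M,\CC)$. By (K3), $\langle\chi,Q'_\mu\rangle$ is the Euler characteristic of $\Tor^A(K_\mu,M)$, which we have just computed. Therefore $\chi=t^{-\delta}L_{m,n}$. By Theorem \ref{thm:bounds}, each $s_\lambda$ receives a contribution only from $i=\low(\lambda)$.
\end{proof}

For example, the Hopf link has $g_{2}=q^{-1}(1+a)(q+t+a)$ and $g_{11}=(1+a)(q+a)$. Since $P_2=s_2-qs_{11}$ and $P_{11}=s_{11}$,
\begin{align}
L_{2,2}=(1+a)\big((q+t+a)\,s_2-qt\,s_{11}\big).
\end{align}
The term $-qt$, which appears in the closing example of \cite{Wilson}, is a first syzygy. For a shape that is not a hook, take $m=n=4$ and $a=0$. The recurrence gives
\begin{align}
\langle L_{4,4},Q'_{22}\rangle&=q^8+q^6t+q^5t+q^4t^2,\\
\langle L_{4,4},Q'_{31}\rangle&=q^7+q^5t+q^4t+q^3t^2+q^2t^3.
\end{align}
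Since $s_{22}=Q'_{22}-qQ'_{31}$, we get $\langle L_{4,4},s_{22}\rangle=-q^3t^3$. This is a single copy of $V_{22}$ among the first syzygies.

\section{Consequences and questions}
\label{sec:cons}

We begin with the module structure. Conditions \eqref{eq:tilt} say that $M_{m,n}$ is a \emph{tilting module} for the affine quasi-hereditary algebra $A$. By Fujita's classification \cite{Fujita}, such a module is a direct sum of shifts of indecomposable tilting modules, one for each partition, and their characters are linearly independent. So $L_{m,n}$ determines $M_{m,n}$ up to isomorphism, as a module over $A$ and hence over $R$.

We turn to the diagonal ideal $J$, with $\deg x_i=q$ and $\deg y_i=t$. Recall that $\nabla$ multiplies the modified Macdonald polynomial $\widetilde H_\mu$ by $q^{n(\mu')}t^{n(\mu)}$.

\begin{cor}
\label{cor:J}
For all $n,k\geq1$ and all $i$,
\begin{align}
\Frob\Tor_i^{\CC[x,y]}\big(J^k\otimes\sgn^{\otimes k},\CC\big)=(-1)^i\sum_{\substack{\lambda\vdash n\\ \low(\lambda)=i}}\langle\nabla^ks_{\lambda'},e_n\rangle\,s_\lambda.
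\end{align}
\end{cor}

\begin{proof}
Let $I=J^k\otimes\sgn^{\otimes k}$ and $\Omega=(1-q)(1-t)$. Haiman proved that $I$ is free over $\CC[y]$ and that $\Frob I=\nabla^kh_n[X/\Omega]$ \cite{H1,H2}. By freeness, the groups in question are $\Tor_i^{\CC[x]}(I/yI,\CC)$.

Gorsky and Hogancamp proved that $I/yI$ is isomorphic, as a graded $\CC[x]$-module and up to a shift, to the part of $M_{n,kn}$ in Hochschild degree zero \cite{GH}. This gives two actions $\pi_1,\pi_2$ of $\Sn_n$ on one $\CC[x]$-module. Both are trivial modulo $(x)$: the first because $J$ is generated by alternating polynomials, and the second by Theorem \ref{thm:main} with $i=0$. The map $\frac1{n!}\sum_w\pi_2(w)\pi_1(w)^{-1}$ is $\CC[x]$-linear, intertwines the two actions, and is the identity modulo $(x)$. So it is an isomorphism of $A$-modules, and $V_\lambda$ occurs only for $i=\low(\lambda)$.

The Euler characteristic of the $\Tor$ groups is $(\Frob I)[X\Omega]$. The operator $\nabla$ is self-adjoint for the product $\langle f,g\rangle_*=\langle(\omega f)[X\Omega],g\rangle$. So the coefficient of $s_\lambda$ is
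\begin{align}
\langle\nabla^kh_n[X/\Omega],s_{\lambda'}\rangle_*=\langle h_n[X/\Omega],\nabla^ks_{\lambda'}\rangle_*=\langle e_n,\nabla^ks_{\lambda'}\rangle.
\end{align}
\end{proof}

The Loehr--Warrington formula \cite{LW}, proved in \cite{BHMPS}, expresses each of these coefficients, up to its sign, as a sum over nested Dyck paths. Corollary \ref{cor:J} says that those paths count syzygies. When $k=1$ and $q=t=1$, the coefficient is the determinant $\det(C_{\lambda_i-i+j})$ of Catalan numbers. The first total Betti numbers of $J$ are as follows.
\begin{center}
\begin{tabular}{c|ccccc}
$n$ & $i=0$ & $1$ & $2$ & $3$ & $4$\\\hline
2 & 2 & 1\\
3 & 5 & 6 & 2\\
4 & 14 & 29 & 21 & 5\\
5 & 42 & 132 & 153 & 76 & 14
\end{tabular}
\end{center}

Next, let $\kappa$ be the identity braid on $d$ strands with every strand cut. Then $\cH(\kappa)$ is the homology of the torus link reduced at all of its components.

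\begin{cor}
\label{cor:red}
For all $m,n\geq1$,
\begin{align}
\Hilb\cH(\kappa)=t^{-\delta}\sum_{\lambda\vdash d}f^\lambda\,(-T)^{-\low(\lambda)}\langle L_{m,n},s_\lambda\rangle.
\end{align}
\end{cor}

\begin{proof}
The complex $N(\kappa)$ is the Koszul resolution of the $A$-module $\CC[\Sn_d]$, so \eqref{eq:ss} has $E_2=\Tor^R(M_{m,n},\CC)$. By Theorem \ref{thm:main}, different columns have no irreducible representation in common. It is therefore enough to show that the differentials commute with each $s_i$.

Write $C(Y)=\HH(X_{m,n}(Y\sqcup1))$. The construction in Lemma \ref{lem:trace} gives a chain map $C(B_iY)\to C(YB_i)$ that is strictly natural in $Y$. It commutes with the two maps to $C(Y)$ up to a homotopy that is also strictly natural in $Y$. Together these define a filtered chain map $C(\sigma_iY)\to C(Y\sigma_i)$. The homotopy raises the filtration degree, so on $E_1$ this map comes from $N(\sigma_iY)\cong N(Y\sigma_i)$. Homotopy equivalences of complexes $Y$ induce isomorphisms from $E_2$ onward. Hence the composite
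\begin{align}
N(\kappa)\simeq N(\sigma_i\sigma_i^{-1}\kappa)\cong N(\sigma_i^{-1}\kappa\sigma_i)\simeq N(\kappa)
\end{align}
acts on the spectral sequence from $E_2$ onward. The last equivalence slides the cuts through $\sigma_i$ and is compatible with the inclusion $R\to\kappa$. By (N1), the composite acts on $H^0N(\kappa)=\CC[\Sn_d]$ as $\pm s_i$. Since $N(\kappa)$ is a projective resolution, it acts on $E_2$ as $\pm s_i$.
\end{proof}

Finally, let $\Pi^\circ\subset\mathrm{Gr}(m,m+n)$ be the top open positroid variety, where all cyclically consecutive Pl\"ucker coordinates are nonzero. Its cohomology is the sum of its pieces $H^{j,(p,p)}$ of degree $j$ and Hodge type $(p,p)$. Galashin and Lam \cite{GL} proved, without assuming $d=1$, that $\dim H^{j,(p,p)}(\Pi^\circ)$ is the coefficient of $q^pT^{-j}$ in the Hilbert series of the homology of $\HH^0(X_{m,n})\otimes_{R_{m+n}}\CC$.

\begin{cor}
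For all $m,n\geq1$, with $t=T^2/q$,
\begin{multline}
\sum_{j,p}\dim H^{j,(p,p)}(\Pi^\circ)\,q^pT^{-j}\\
=(1+q/T)^{m+n-d}\,t^{-\delta}\sum_{\lambda\vdash d}f^\lambda(-T)^{-\low(\lambda)}\langle L_{m,n},s_\lambda\rangle\Big|_{a=0}.
\end{multline}
\end{cor}

\begin{proof}
The terms of $\HH^0(X_{m,n})$ are free over $R_{m+n}$, so tensoring with $\CC$ is the same as cutting all $m+n$ strands. Once the first $d$ strands are cut, every other variable is null-homotopic, and each further cut multiplies the Hilbert series by $1+q/T$. Now apply Corollary \ref{cor:red}.
\end{proof}

For example, the top open positroid variety in $\mathrm{Gr}(3,6)$ has Poincar\'e polynomial
\begin{align}
(1+z)^3(1+2z+2z^2+2z^3+3z^4+2z^5+z^6).
\end{align}

Our results leave two questions open.
\begin{enumerate}
\item We have found the terms of the resolution of $J^k$, but not its differentials. Can they be described using nested Dyck paths?
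\item The problem in \cite[\S1.2]{HM} is posed over $\mathbb Z$ and includes one exterior variable for each component. We have treated only the polynomial variables, over $\CC$. How do the exterior variables act, and do the Betti numbers change in small characteristic?
\end{enumerate}

\end{document}
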